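\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Flat free boundaries in the two-phase Stefan problem]{Flat free boundaries in the two-phase Stefan problem with a possibly degenerate phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flat free boundaries in the two-phase Stefan problem with a bounded source are $C^{1,\alpha}$ in space for every $\alpha<1$, and smooth when the source is smooth. Either phase may degenerate, and the spatial estimates of all orders are uniform in the Hele-Shaw limit. For nondegenerate initial temperatures of linear growth, flatness is needed at one time only: an $\eps$-flat interface is a regular graph after a time of order $\eps$.
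\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the two-phase Stefan problem with a distributed source,
\begin{equation}\label{SP}
\begin{cases}
\lambda\kappa_\pm u_t=\Delta u+f&\text{in }\Omega^\pm,\\
V=|\nabla u^+|-|\nabla u^-|&\text{on }\Gamma.
\end{cases}
\end{equation}
The liquid $\Omega^+$ and the solid $\Omega^-$ are disjoint, relatively open subsets of a cylinder in $\R^n\times\R$, $n\ge2$. The free boundary $\Gamma$ is the complement of their union, and $V$ is the outward normal velocity of $\Omega^+$. The temperature $u$ is continuous, with $\pm u\ge0$ in $\Omega^\pm$ and $u=0$ on $\Gamma$, and $u^\pm=\max\{\pm u,0\}$. The source $f$ is bounded, with sup norm $\|f\|$. The one-phase problem is the case $u^-\equiv0$.

The parameter $\lambda\in(0,1]$ records the scale. Indeed, the dilation
\begin{equation}\label{dil}
u\mapsto r^{-1}u(rx,rt)
\end{equation}
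replaces $\lambda$ by $r\lambda$ and $f$ by $rf(rx,rt)$, so \eqref{SP} in a unit cylinder is the usual Stefan problem in a cylinder of size $\lambda$. We fix a large constant $K$ and assume $K^{-1}\le\kappa_\pm\le K$. Constants are called universal if they depend only on $n$ and $K$. In particular they do not depend on $\lambda$.

For $f=0$, Athanasopoulos, Caffarelli and Salsa proved that $\Gamma$ is $C^1$ if it is Lipschitz and $u$ is nondegenerate \cite{ACS1}, or if $u$ is $\eps$-monotone in a suitable cone of space-time directions \cite{ACS2}. Koch \cite{K} showed that nondegenerate classical solutions are smooth. Choi and Kim \cite{CK} obtained regularization from initial interfaces with small Lipschitz constant. One-phase problems can also be studied through the obstacle problem (see \cite{C}, and \cite{AK} for the Hele-Shaw flow), but that approach relies on the monotone motion of $\Gamma$, which fails with two phases.

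De Silva, Forcillo and Savin \cite{DFS} brought the linearization method of \cite{D} to the Stefan problem. They proved that, for $u^-\equiv0$ and $f=0$, a nondegenerate solution whose free boundary is flat at each time is smooth, with a flatness threshold and a spatial $C^{1,\alpha}$ bound (for some small $\alpha$) independent of $\lambda$. One-phase problems with sources or with fully nonlinear operators were then treated in \cite{FFGJ,FGJ1,W}.

The extension of the method to two phases with a source was proposed by Salsa \cite[Open problem 7]{S}; the elliptic analogue is \cite{DFSa}. Recently Ferrari, Giovagnoli and Jesus \cite{FGJ2} developed the theory of the linear transmission problem that the hodograph transform produces when $u$ is close to a two-plane function with \emph{both} slopes bounded below. They leave open the general case of a flat free boundary, in which one phase may be small \cite[Section 2]{FGJ2}. We treat that case here.

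Solutions are understood in the following viscosity sense.

\begin{defn}\label{visc}
We say that $u$ solves \eqref{SP} if the equations in $\Omega^\pm$ hold in the sense of distributions, and the next property holds both for $(u,\Omega^+)$ and for $(-u,\Omega^-)$. Let $(x_0,t_0)\in\Gamma$, with $t_0$ later than the initial time. Let $d\in C^{2,1}$ satisfy $d=0$ and $|\nabla d|=1$ at $(x_0,t_0)$, and let $p,q\ge0$. If for some $r>0$
$$\{d>0\}\subset\Omega^+\quad\text{and}\quad u\ge p\,d^+-q\,d^-\qquad\text{in }B_r(x_0)\times(t_0-r,t_0),$$
then $d_t(x_0,t_0)\ge p-q$.
\end{defn}

This class contains the classical solutions and the viscosity solutions of \cite{DFS}; see Section \ref{S6}. We write $\Omega^\pm_t$, $\Gamma_t$ for time slices, and $\nabla$, $\Delta$, $D^k$ act on the space variables. We call $\Gamma_t$ \emph{$\eps_0$-flat in $B_1$} if there is an affine function $\ell_t(x)$ with
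$$|\nabla\ell_t|=1,\qquad B_1\cap\{\pm\ell_t>\eps_0\}\subset\Omega_t^\pm .$$
No relation is assumed between the functions $\ell_t$ at different times. Our main result is the following.

\begin{thm}\label{Main}
Let $u$ solve \eqref{SP} in $B_1\times[-K^{-1},0]$, and assume that
\begin{equation}\label{nd}
|u|\le K,\qquad \max_{\overline B_{3/4}}|u(\cdot,t)|\ge K^{-1}\quad\text{for each }t.
\end{equation}
There are universal $\eps_0,r_0>0$ with the following property. If $\|f\|\le\eps_0$ and each $\Gamma_t$ is $\eps_0$-flat in $B_1$, then in the $r_0$-neighborhood of any point of $\Gamma\cap(B_{1/2}\times[-(2K)^{-1},0])$ we have, after a rotation,
\begin{equation}\label{graph}
\Omega^\pm=\{\pm(x_n-h(x',t))>0\}.
\end{equation}
Moreover:

a) $h_t$ is H\"older continuous, $\nabla u^\pm$ are H\"older continuous up to $\Gamma$, and the free boundary condition holds pointwise. For every $\alpha\in(0,1)$,
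$$\|h_t\|_{L^\infty}+\|\nabla h\|_{C^\alpha_{x',t}}\le C(n,K,\alpha).$$

b) If $f$ agrees in $\Omega^\pm$ with functions $f_\pm$ that are smooth in the whole cylinder, then $h\in C^\infty$ and $u^\pm$ are $C^\infty$ up to $\Gamma$. For every $k\ge1$,
$$|D^kh|+|D^kh_t|\le C_k,$$
where $C_k$ depends only on $n,K,k$ and on bounds for the $x$-derivatives of $f_\pm$.
\end{thm}

For $u^-\equiv0$ and $f=0$, the hypotheses are those of \cite[Theorem 1.1]{DFS} after the dilation \eqref{dil}, and b) upgrades the uniform $C^{1,\alpha}$ bound obtained there to all orders. In general \eqref{nd} concerns only $|u|$. One phase may be arbitrarily small, the dominant phase may change with time, and the front may stop or reverse. Some lower bound is needed, since $u\equiv0$ is a solution for any stationary partition.

We deduce Theorem \ref{Main} from a statement in which flatness is assumed at a single time.

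\begin{thm}\label{Main1}
Let $u$ solve \eqref{SP} in $B_1\times[0,T]$ and satisfy \eqref{nd}. Assume that for some $\eps>0$, at time $t=0$,
\begin{equation}\label{init}
\{\pm x_n>\eps\}\subset\Omega^\pm_0,\qquad |u|\le K(|x_n|+\eps),\qquad u^+\ge K^{-1}(x_n-\eps)^+\qquad\text{in }B_1.
\end{equation}
There are universal $c_0,C_0$ such that, if $T\le c_0$ and $\|f\|\le c_0$, then \eqref{graph} holds in
$$B'_{1/2}\times(-\tfrac12,\tfrac12)\times[C_0\eps,T].$$
Conclusions a) and b) hold there, the bounds being those for $\tau^{-1}h(\tau x',\tau t)$ on $\frac12\le t\le1$, for any $\tau\in[2C_0\eps,T]$.
\end{thm}

Inside the strip $\{|x_n|\le\eps\}$ the initial phases are arbitrary. The order $\eps$ of the waiting time cannot be improved; see Remark \ref{sharp}. Both theorems reduce to a result for solutions that are close to a moving two-plane function. Let $\cC_r(x_0,t_0):=B_r(x_0)\times(t_0-r,t_0]$ and $\cC_r:=\cC_r(0,0)$.

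\begin{defn}\label{flat}
We say that $u$ is \emph{$\eps$-flat in $\cC_r(x_0,t_0)$}, with unit direction $\nu$ and slopes $a_\pm(t)\ge0$ of class $C^1$, if there is $b(t)$ such that
$$b'=a_--a_+,\qquad \lambda r^2|a_\pm'|\le\eps,$$
and, with $\ell:=x\cdot\nu-b(t)$, we have in $\cC_r(x_0,t_0)$
$$\{\pm\ell>\eps r\}\subset\Omega^\pm,\qquad (a_\pm-\eps)(\pm\ell-\eps r)^+\le u^\pm\le(a_\pm+\eps)(\pm\ell+\eps r)^+ .$$
\end{defn}

This notion is invariant under \eqref{dil}, and it becomes weaker as $\eps$ increases.

\begin{thm}\label{Main2}
Let $u$ solve \eqref{SP} in $\cC_1$, with $(0,0)\in\Gamma$ and $\|f\|\le1$. Assume that $u$ is $\eps_1$-flat in $\cC_1$ with direction $e_n$ and
\begin{equation}\label{sum}
K^{-1}\le a_++a_-\le K.
\end{equation}
If $\eps_1$ is small and universal, then \eqref{graph}, a) and b) hold in $B'_{1/2}\times(-\frac12,\frac12)\times(-(8K)^{-1},0]$.
\end{thm}

The use of planes with time-dependent slopes, and their iteration in hyperbolic cylinders, are taken from \cite{DFS}. The improvement of flatness is proved differently, because a degenerate phase has no hodograph transform. We linearize in a long thin strip around the front, and use the values of $u$ itself as data on the two faces of the strip. The displacement $\varphi(x',t)$ of the front then solves
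\begin{equation}\label{LP}
\varphi_t+\big(a_+(t)+a_-(t)\big)\,|D|\coth|D|\,\varphi=g,\qquad |D|:=(-\Delta_{x'})^{1/2},
\end{equation}
with $g$ smooth in $x'$. Only the sum of the slopes appears. Moreover, the symbol $|\xi|\coth|\xi|$ is at least $1$, so the unknown position of $\Gamma$ at the ends of the strip has an exponentially small effect. We can therefore trap $u$ between two explicit barriers. No Harnack inequality at the free boundary, compactness argument, or separate treatment of the degenerate case is required.

In Section \ref{S2} we reduce Theorems \ref{Main} and \ref{Main1} to Theorem \ref{Main2}. In Section \ref{S3} we state the improvement of flatness and derive part a) of Theorem \ref{Main2}. Section \ref{S4} solves the linearized problem and constructs the barriers, and Section \ref{S5} proves part b). Section \ref{S6} contains the proof of the comparison lemma and comments on Definition \ref{visc}. For linear parabolic equations we use the maximum principle, the Hopf lemma, the Harnack and weak Harnack inequalities, and the Schauder estimates, for which we refer to \cite{L}. They are always applied in the time variable $t/\lambda$.

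\section{Reduction to flat solutions}\label{S2}

In this section we assume Theorem \ref{Main2} and prove the other two theorems. Set
$$H_\pm:=\lambda\kappa_\pm\p_t-\Delta .$$
The free boundary condition enters only through the next lemma, which is proved in Section \ref{S6}.

\begin{lem}[Comparison]\label{comp}
Let $D=\{(x,t):x-\xi(t)\in O,\ t_1<t\le t_2\}$, with $O$ bounded and open, $\xi\in C^1$, and $\overline D$ contained in the domain of $u$. Let $d\in C^{2,1}(\overline D)$ with $\nabla d\ne0$ on $\{d=0\}$. Let $\Psi_\pm\in C^{2,1}(\overline D\cap\{\pm d\ge0\})$ vanish on $\{d=0\}$ and satisfy

(i) $H_+\Psi_+\le-\|f\|$ where $\Psi_+>0$, and $H_-\Psi_-\ge\|f\|$ where $d<0$;

(ii) $d_t<\nabla d\cdot(\nabla\Psi_++\nabla\Psi_-)$ on $\{d=0\}$.

\noindent If the relations
\begin{equation}\label{order}
\{d\ge0\}\subset\Omega^+,\qquad u^+\ge\Psi_+\ \text{ in }\{d\ge0\},\qquad u^-\le\Psi_-\ \text{ in }\{d\le0\}
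\end{equation}
hold on the parabolic boundary $\p_pD$, then they hold in $\overline D$.
\end{lem}

Every statement of this kind has a symmetric version with the phases exchanged. We first bound the speed of the front, as in \cite[Lemma 2.2]{DFS}.

\begin{lem}\label{speed}
Let $A>0$, $A\ge\rho\|f\|$. Assume that $\overline B_\rho(x_0)\subset\Omega^+_{t_1}$, and that $u^-\le A(|x-x_0|-\rho)^+$ on the parabolic boundary of $B_{2\rho}(x_0)\times(t_1,t_2]$. Set $r(t):=\rho-CA(t-t_1)$, with $C=C(n)$ large. As long as $t\le t_2$ and $r(t)\ge\rho/2$,
$$\overline B_{r(t)}(x_0)\subset\Omega_t^+,\qquad u^-\le CA(|x-x_0|-r(t))^+\quad\text{in }B_{2\rho}(x_0).$$
\end{lem}

\begin{proof}
Let $g(s)=e^{3n}(1-e^{-2ns})$, so that $g'\ge1$ on $[0,3/2]$. We apply Lemma \ref{comp} with
$$d=r(t)^2-|x-x_0|^2,\qquad\Psi_+=0,\qquad\Psi_-=A\rho\,g\Big(\frac{|x-x_0|-r(t)}{\rho}\Big).$$
Condition (i) holds since $\p_t\Psi_-\ge0$ and $\Delta\Psi_-\le-2A/\rho$. Condition (ii) reads $r'<-Ag'(0)$. The ordering on the parabolic boundary follows from $g(s)\ge s$.
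\end{proof}

Taking $A=m/\rho$ with $m\ge\rho^2$, and assuming $\|f\|\le1$, we obtain
\begin{equation}\label{F}
\begin{gathered}
\overline B_{2\rho}(x)\subset\Omega^\pm_t,\qquad u^\mp\le m\ \text{ in }\overline B_{2\rho}(x)\times[t,t'],\qquad t'-t\le c\rho^2/m\\
\Longrightarrow\quad x\in\Omega^\pm_{t'}.
\end{gathered}
\end{equation}

\subsection{Flatness at all times}
The next lemma provides the initial conditions \eqref{init}.

\begin{lem}\label{growth}
Under the hypotheses of Theorem \ref{Main}, for each $t\ge-\frac3{4K}$,
$$|u(\cdot,t)|\le C(|\ell_t|+\eps_0)\quad\text{in }B_{2/3}.$$
Moreover, for a choice of sign depending only on $t$,
$$u^\pm(\cdot,t)\ge c(\pm\ell_t-C\eps_0)\quad\text{in }B_{2/3}\cap\{|\ell_t|\le c\}.$$
\end{lem}

\begin{proof}
\textbf{Step 1: displacement.} Let $t\le t'\le t+c$ and $\delta:=\eps_0+\sqrt{t'-t}$. We claim that
\begin{equation}\label{disp}
B_{15/16}\cap\{\pm\ell_{t'}>C\delta\}\subset\Omega_t^\pm .
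\end{equation}
Let $\rho$ be a large multiple of $\delta$, and let $x\in B_{15/16}\setminus\Omega^+_t$. Then $\ell_t(x)\le\eps_0\le\rho$, so $\bar x:=x-5\rho\nabla\ell_t$ satisfies $\overline B_{2\rho}(\bar x)\subset\Omega_t^-$. By \eqref{F} with $m=K$ we get $\bar x\in\Omega^-_{t'}$. Hence $\ell_{t'}(\bar x)\le\eps_0$ and $\ell_{t'}(x)\le6\rho$. This proves \eqref{disp} for the upper sign, and the other case is symmetric.

\textbf{Step 2: H\"older growth.} Let $x_0\in B_{7/8}$, $t_0\ge-\frac7{8K}$ and $P_r:=B_r(x_0)\times(t_0-\lambda r^2,t_0]$. The function $u^+$ is a subsolution of $H_+u^+\le\|f\|$ in the whole cylinder. If $C(|\ell_{t_0}(x_0)|+\eps_0)\le r\le c$, then by \eqref{disp} it vanishes in
$$B_{r/4}\big(x_0-\tfrac r2\nabla\ell_{t_0}\big)\times(t_0-c\lambda r^2,t_0].$$
The weak Harnack inequality gives $\sup_{P_{cr}}u^+\le(1-c)\sup_{P_r}u^++Cr^2$, and the same holds for $u^-$. By iteration there is a universal $\beta\in(0,\frac12)$ such that
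\begin{equation}\label{hold}
\sup_{P_r}|u|\le C\big(r+|\ell_{t_0}(x_0)|+\eps_0\big)^{2\beta}\qquad\text{for all }r\le c.
\end{equation}

\textbf{Step 3: improved displacement.} We repeat Step 1 for $x\in B_{13/16}$ and $t\ge-\frac7{8K}$, now with $\rho=\eps_0+C\delta^{1+\beta}$. If $y\in\overline B_{2\rho}(\bar x)\subset\Omega_t^-$ and $s\in[t,t']$, then $\ell_s(y)\le C\delta$ by \eqref{disp}. If also $u(y,s)>0$, then $\ell_s(y)\ge-\eps_0$, and \eqref{hold} gives $u(y,s)\le C\delta^{2\beta}$. So \eqref{F} applies with $m=C\delta^{2\beta}$, and for a universal $C_1>1$ we obtain
\begin{equation}\label{disp2}
B_{13/16}\cap\big\{\pm\ell_{t'}>C_1\big(\eps_0+(t'-t)^{\frac{1+\beta}2}\big)\big\}\subset\Omega^\pm_t .
\end{equation}

\textbf{Step 4: linear bounds.} We use the classical barriers for $C^{1,\beta}$ domains. Fix $t_0\ge-\frac3{4K}$ and assume $\nabla\ell_{t_0}=e_n$. For $x_0\in B_{3/4}$ and $t\le t_0$ set
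$$r:=\Big(|x-x_0|^2+\frac{t_0-t}\lambda\Big)^{1/2},$$
\begin{align*}
d_1&:=(x-x_0)_n+3C_1r^{1+\beta},& w_1&:=d_1-Nd_1^{1+\beta},\\
d_2&:=(x-x_0)_n-3C_1r^{1+\beta},& w_2&:=d_2+Nd_2^{1+\beta}.
\end{align*}
For small $r$ we have $|\nabla d_i|\ge\frac12$, $d_i\le2r$ and $|H_\pm d_i|\le Cr^{\beta-1}$. Choose $N$ large and then $r_1$ small. In $\{d_i>0,\ r\le r_1\}$ we get
$$H_\pm w_1\ge1,\qquad H_\pm w_2\le-1,\qquad d_i/2\le w_i\le2d_i .$$

Suppose $\ell_{t_0}(x_0)=-C_1\eps_0$. By \eqref{disp2}, $d_1\ge r^{1+\beta}$ in $\{u>0,\ r\le r_1\}$. The maximum principle in this set gives $u\le Cw_1$, hence $u^+(x_0+se_n,t_0)\le Cs$ for $0<s<r_1$. Together with the symmetric bound for $u^-$, this proves the first assertion.

For the second, let $\bar t=t_0-\frac32\lambda r_1^2$ and pick $\bar x\in\overline B_{3/4}$ with $|u(\bar x,\bar t)|\ge K^{-1}$. If $r_1$ and $\eps_0$ are small, \eqref{hold} gives $|\ell_{t_0}(\bar x)|\ge c$, with $c$ independent of $r_1$. Say $\ell_{t_0}(\bar x)\ge c$. By \eqref{disp2}, the cylinder
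$$\big(B_{13/16}\cap\{\ell_{t_0}>C_1\eps_0+2C_1r_1^{1+\beta}\}\big)\times(t_0-2\lambda r_1^2,t_0]$$
lies in $\Omega^+$, and it contains $(\bar x,\bar t)$. Now suppose $\ell_{t_0}(x_0)=C_1\eps_0$. For $\eps_0$ small, the Harnack inequality in this cylinder gives $u\ge c$ on $\{r=r_1,\ d_2\ge0\}$. Since $\{d_2>0,\ r<r_1\}\subset\Omega^+$, the maximum principle yields $u\ge cw_2$ in that set. Thus $u(x_0+se_n,t_0)\ge cs$ for $0<s<r_1$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{Main1} implies Theorem \ref{Main}]
Let $(x_0,t_0)\in\Gamma$ be as in Theorem \ref{Main} and let $\tau$ be small. For $|t-t_0|\le\tau$ we have
$$|\ell_t(x_0)|\le C(\eps_0+\sqrt\tau),$$
by \eqref{F} if $t\le t_0$ and by \eqref{disp} if $t\ge t_0$. Let $x_1$ be the projection of $x_0$ on $\{\ell_{t_0-\tau}=0\}$. For a small universal $r$ consider
$$r^{-1}u(x_1+rx,\,t_0-\tau+rt),\qquad 0\le t\le T:=r^{-1}\min\{2\tau,\tau-t_0\}.$$
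Assume $\eps_0+\sqrt\tau\le cr$. After a rotation, and possibly an exchange of the phases, Lemma \ref{growth} shows that this function satisfies \eqref{nd} and \eqref{init}, with $\eps=C\eps_0/r$ and a universal constant in place of $K$. We choose $\tau$ so that $2\tau/r\le c_0$, and then $\eps_0\le c_0$ so that $4C_0\eps\le\tau/r$. Theorem \ref{Main1} gives the conclusion.
\end{proof}

\subsection{Flatness at one time}

\begin{lem}\label{onetime}
Under the hypotheses of Theorem \ref{Main1} there is a universal $K_1\ge K$ with the following property. Let $\gamma>0$ be small, and let $c_0$ be small and $C_0$ large depending on $\gamma$. For $\tau\in[C_0\eps,T]$ and $|x_0'|\le\frac12$, the set $\Gamma_\tau\cap(\{x_0'\}\times(-\frac12,\frac12))$ is nonempty and has diameter at most $10\gamma\tau$. If $x_0$ belongs to it, then $u$ is $10\gamma$-flat in $\cC_{\tau/2}(x_0,\tau)$, with direction $e_n$ and $K_1^{-1}\le a_++a_-\le K_1$.
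\end{lem}

\begin{proof}
\textbf{Step 1: linear growth.} At $t=0$ we have $u^-\le2K(2\eps-x_n)^+$. We apply Lemma \ref{speed} with $\rho=1/64$ and $A=64K$ to balls centered at heights at least $2\eps+\rho$, and argue symmetrically for $u^+$. This gives, for a universal $C_2\ge1$,
\begin{equation}\label{lin}
\{\pm x_n>C_2(\eps+t)\}\subset\Omega^\pm,\qquad|u|\le C_2(|x_n|+\eps+t)\qquad\text{in }\overline B_{7/8}\times[0,T].
\end{equation}

\textbf{Step 2: the slopes.} Put $u_\pm(x,t):=u^\pm(x',\pm x_n,t)$. Let $U_\pm$ solve $H_\pm U_\pm=0$ in $B_{7/8}^+\times(0,T]$, with data $\min\{u_\pm,C_2x_n\}$ on the parabolic boundary. Then $0\le U_\pm\le C_2x_n$. For fixed $t$, we use \eqref{lin} and the maximum principle in $\{x_n>C_2(\eps+t)\}$ up to time $t$, with the barrier $C(\eps+t)+\|f\|(x_n-x_n^2/2)$. We get
\begin{equation}\label{uU}
|u_\pm-U_\pm|\le C(\eps+t)+\|f\|x_n\qquad\text{in }B^+_{7/8}.
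\end{equation}
Define $a_\pm(t):=\p_nU_\pm(x_0',0,t)\in[0,C_2]$. After odd reflection, interior estimates at scale $\sqrt t$ give
\begin{equation}\label{tay}
\lambda|a_\pm'|\le\frac Ct,\qquad|U_\pm-a_\pm x_n|\le\frac C{\sqrt t}\,|x-(x_0',0)|\,x_n\quad\text{if }|x-(x_0',0)|\le\frac{\sqrt t}2.
\end{equation}

We claim that $a_++a_-\ge c$ for $t\ge\eps$. Suppose first that $t\ge\lambda$. By \eqref{nd}, \eqref{lin} and \eqref{uU}, at time $t-\lambda/2$ one of the functions $U_\pm$ is at least $(2K)^{-1}$ at a point of $\overline B_{3/4}\cap\{x_n\ge c\}$. The claim follows from the Harnack inequality and the Hopf lemma.

Suppose next that $t<\lambda$. Let $W$ solve $H_+W=0$ in $B_{7/8}^+$ with zero lateral data and initial data $x_n\zeta$, where $\zeta$ is a radial cutoff equal to $1$ in $B_{3/4}$. Then $W(x_0',x_n,t)\ge cx_n$ for $x_n\le\frac18$ and $t\le\lambda$, by continuity of $\nabla W$ for small $t/\lambda$ and by the Hopf lemma afterwards. By \eqref{init}, $U_+\ge K^{-1}(W-\eps)$. We evaluate at $x_n=\varsigma\sqrt t$ and use \eqref{tay} and $\eps\le t\le c_0$, to find
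$$a_+\ge c-C\varsigma-\sqrt{c_0}/\varsigma .$$
Taking $\varsigma$ and then $c_0$ small proves the claim. This fixes $K_1$, independently of $\gamma$.

\textbf{Step 3: the position of the front.} Translate $x_0'$ to the origin and apply \eqref{dil} with $r=\tau$. We keep the names $u,a_\pm,H_\pm$. Let $s$ be small and $N$ large, to be chosen depending on $\gamma$, and take $C_0\ge1/s$. If $c_0$ is small, \eqref{lin}--\eqref{tay} give, in $B_{2N}\times[s,1]$,
\begin{equation}\label{rough}
\{\pm x_n>C_3t\}\subset\Omega^\pm,\qquad|u^\pm-a_\pm x_n^\pm|\le C_3t+\frac\gamma4x_n^\pm,\qquad\lambda\tau|a_\pm'|\le\frac{C\tau}s,
\end{equation}
with $C_3\ge1$ universal. Set $s:=\gamma^2/(8C_3)$ and $A:=K_1+8C_3/\gamma$. Define $b$ by $b'=a_--a_+$, $b(s)=0$, and let
$$k:=b(t)+\gamma+3\gamma t+AN^{-2}|x'|^2,\qquad d:=x_n-k,$$
$$\Psi_\pm:=a_\pm z\mp\gamma\Big(z-\frac{z^2}{8N}\Big),\qquad z=\pm d .$$
We apply Lemma \ref{comp} in $D=\{|x'|<N,\ |x_n|<N,\ s<t\le1\}$, where $N$ is a large multiple of $A/\gamma$. In $D$ we have $|k|\le3A$ and $|d|\le2N$, so
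\begin{equation}\label{psib}
\Psi_+\le(a_+-\tfrac34\gamma)z,\qquad\Psi_-\ge(a_-+\tfrac34\gamma)z .
\end{equation}
The source is now bounded by $\tau$. Condition (i) holds for small $\tau$, since
$$\pm H_\pm\Psi_\pm\le-\frac\gamma{4N}+\frac{CA}{N^2}+\frac{CN\tau}s\le-\tau .$$
Condition (ii) reads $a_+-a_--3\gamma<|\nabla d|^2(a_+-a_--2\gamma)$. It holds because $|\nabla d|^2=1+O(A^2/N^2)$.

On $\{|x_n|=N\}$, \eqref{order} follows from \eqref{rough} and \eqref{psib}, as $\gamma N\gg A$. On the rest of $\p_pD$ we have $\gamma k\ge8C_3t$, so $\{d\ge0\}\subset\Omega^+$ there. At such a point with $d\ge0$, either $a_+\le\frac34\gamma$ and $\Psi_+\le0$, or
$$u^+\ge(a_+-\tfrac\gamma4)(d+k)-C_3t\ge\Psi_++\tfrac\gamma2k-C_3t\ge\Psi_+ .$$
At such a point with $d\le0$, either $u^-=0$, or $x_n\le C_3t$. In the latter case $z\ge x_n^-+k/2$, and
$$\Psi_-\ge(a_-+\tfrac\gamma4)x_n^-+\tfrac38\gamma k\ge u^- .$$

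Thus \eqref{order} holds in $\overline D$. For $|x'|\le1$ we have $0\le k-b\le5\gamma$. Combining this with the symmetric barrier we obtain, for $\ell=x_n-b(t)$,
$$\{\pm\ell>5\gamma\}\subset\Omega^\pm,\qquad(a_\pm-\gamma)(\pm\ell-5\gamma)^+\le u^\pm\le(a_\pm+\gamma)(\pm\ell+5\gamma)^+$$
in $\overline D\cap\{|x'|\le1\}$. By \eqref{lin}, the vertical segment in the statement contains no point of $\Gamma$ with $|x_n|\ge N$. Finally $C\tau/s\le\gamma$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
We use Lemma \ref{onetime} with $10\gamma=\eps_1<\frac14$, where $\eps_1$ is the constant of Theorem \ref{Main2} for $K_1$. That theorem applies in each cylinder $\cC_{\tau/2}(x_0,\tau)$. By the diameter bound, each vertical segment meets $\Gamma_\tau$ exactly once. Hence the local graphs are parts of a single graph, which satisfies the stated estimates.
\end{proof}

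\begin{rem}\label{sharp}
Suppose that initially $\overline B_{\eps/4}(\pm\frac\eps2e_n)\subset\Omega_0^\mp$, which \eqref{init} allows. By \eqref{lin} and \eqref{F} with $m=C\eps$, the centers of these balls keep their phases up to time $c\eps$. So \eqref{graph} fails for $t\le c\eps$.
\end{rem}

\section{The iteration}\label{S3}

We now state the improvement of flatness and deduce the first part of Theorem \ref{Main2}.

\begin{prop}[Improvement of flatness]\label{IF}
Given $\alpha\in(0,1)$, there are $\theta,\eta>0$ small and $C$ large, depending only on $n,K,\alpha$, with the following property. Let $u$ solve \eqref{SP} in $\cC_1$, with $(0,0)\in\Gamma$. Assume that $u$ is $\eps$-flat in $\cC_1$, with direction $\nu$ and slopes satisfying \eqref{sum}, and that
$$\eps\le\eta,\qquad\lambda+\|f\|\le\eta\eps .$$
Then $u$ is $\theta^\alpha\eps$-flat in $\cC_\theta$, with a direction $\tilde\nu$ and slopes $\tilde a_\pm$ such that
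$$|\tilde\nu-\nu|+|\tilde a_\pm-a_\pm|\le C\eps .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{Main2}, part a)]
Let $\theta,\eta$ correspond to $\alpha=\frac12$ and to $2K$. Fix a small universal $\eps\le\eta$, set $r:=\eta\eps/2$, and assume $\eps_1\le\eps r$. Take $(x_0,t_0)\in\Gamma$ with $|x_0'|\le\frac34$ and $t_0>-(4K)^{-1}$. Since $|b(0)|\le\eps_1$ and $|b'|\le K$, we have $|x_0\cdot e_n|\le\frac14+2\eps_1$.

The function $u$ is $\eps$-flat in $\cC_r(x_0,t_0)$, and $r(\lambda+\|f\|)\le\eta\eps$. We apply Proposition \ref{IF} repeatedly, with
$$r_k=r\theta^k,\qquad\eps_k=\eps\theta^{k/2}.$$
The condition $r_k(\lambda+\|f\|)\le\eta\eps_k$ persists. So does \eqref{sum} with $2K$, since the slopes change by at most $C\eps$ in total. The directions converge to some $\nu$, with $|\nu_k-\nu|\le C\eps_k$. Consequently, for $\rho\le r$ and $t\in(t_0-\rho,t_0]$ there is a number $b_\rho(t)$ with $|b_\rho(t)|\le4K|t-t_0|$ and
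\begin{equation}\label{camp}
B_\rho(x_0)\cap\big\{\pm\big((x-x_0)\cdot\nu-b_\rho(t)\big)>C\eps\rho\,(\rho/r)^{1/2}\big\}\subset\Omega_t^\pm .
\end{equation}
Here $C$ does not depend on $\eps$.

Every vertical line over $B'_{3/4}$ meets $\Gamma_{t_0}$, by connectedness, and the intersection has diameter at most $2\eps_1$. Since $|\nu-e_n|\le C\eps$, \eqref{camp} with $t=t_0$ shows that it is a single point. This defines $h$ on $B'_{3/4}\times(-(4K)^{-1},0]$. The same inclusion gives a first order expansion of $h(\cdot,t_0)$ at $x_0'$ with a uniform remainder, so $h(\cdot,t_0)$ is uniformly $C^{1,1/2}$. Using this and \eqref{camp} with $\rho=16K|t-t_0|$, we find
$$|h(x_0',t)-h(x_0',t_0)|\le C|t-t_0|,\qquad|\nabla h(x_0',t)-\nabla h(x_0',t_0)|\le C|t-t_0|^{1/2}.$$

Now let $\alpha<1$ be arbitrary. Both $\eps_k$ and $r_k/\eps_k$ tend to zero. After a number of steps depending only on $n,K,\alpha$, we may therefore continue with the constants of Proposition \ref{IF} for $\alpha$ and $4K$. Then \eqref{camp} holds with the width $C(\alpha)\rho^{1+\alpha}$, and we obtain the $C^\alpha$ bound for $\nabla h$.

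In the time variable $t/\lambda$, the function $h$ is still Lipschitz in time, and the phases are parabolic $C^{1,\alpha}$ domains with uniform bounds. By the boundary $C^{1,\alpha}$ estimate for the Dirichlet problem \cite[Chapter IV]{L}, $\nabla u^\pm$ are locally $C^\alpha$ up to $\Gamma$, uniformly in $\lambda$, with respect to the distance
\begin{equation}\label{dist}
|x-y|+(|t-s|/\lambda)^{1/2}.
\end{equation}
In particular, the slopes at step $k$ equal $|\nabla u^\pm(x_0,t_0)|+o(1)$ for $0\le t_0-t\le r_k/(16K)$. Since $b_k'$ is their difference, for these times
$$\nu_n\big(h(x_0',t)-h(x_0',t_0)\big)=\big(|\nabla u^-|-|\nabla u^+|\big)(x_0,t_0)\,(t-t_0)+o(r_k).$$
Choosing $r_k$ comparable to $t_0-t$, we see that the left time derivative of $h$ is
$$\big(|\nabla u^-|-|\nabla u^+|\big)\sqrt{1+|\nabla h|^2}.$$
This function is H\"older continuous. Hence it equals $h_t$, and the free boundary condition holds pointwise.
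\end{proof}

\section{The linearized problem and the barriers}\label{S4}

This section is devoted to Proposition \ref{IF}. We may assume $\nu=e_n$. Let $R$ be large, to be fixed at the end depending on $n,K,\alpha$. The constant $\eta$ is chosen after $R$.

We apply \eqref{dil} with $r=1/L$, where $L:=4(n+K)R$, and relabel $L\eps$ as $\eps$. The functions
$$u_\pm(x',z,t):=u^\pm(x',b(t)\pm z,t)$$
are then defined for $x'\in\overline Q_{2R}$, $|z|\le2$, $-2R\le t\le0$, where $Q_R:=(-R,R)^{n-1}$. We have $\{\pm(x_n-b)>\eps\}\subset\Omega^\pm$ and
\begin{equation}\label{hyp}
\begin{gathered}
(a_\pm-\eps)(z-\eps)^+\le u_\pm\le(a_\pm+\eps)(z+\eps)^+,\\
\lambda|a_\pm'|\le\eps,\qquad|b(0)|\le\eps,\qquad\eps\le L\eta,\qquad\lambda+\|f\|\le\eta\eps .
\end{gathered}
\end{equation}
Set $a:=a_++a_-$ and $M:=R^n$. The constants $c,C$ and those in $O(\cdot)$ are independent of $R$. We write $o(\eps)$ for any quantity bounded by $C(R)\eta\eps$. This includes $C(R)(\eps^2+\lambda+\|f\|)$.

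\subsection{The linear problem in a strip}

\begin{lem}\label{linear}
There are functions $\varphi(x',t)$ and $G_\pm(x',z,t)$, defined for $x'\in\overline Q_R$, $0\le z<1$, $-R\le t\le0$, smooth in space and with all space derivatives $C^1$ in $t$, such that
\begin{align}
&G_\pm=0,\qquad\varphi_t=\p_zG_--\p_zG_+\qquad\text{on }\{z=0\},\label{L1}\\
&H_\pm(a_\pm z+\eps G_\pm)=\mp\eps a_\pm\Delta\varphi+O(M\eps^2),\label{L2}\\
&|u_\pm-a_\pm(z\mp\eps\varphi)-\eps G_\pm|\le CM\eps(1-z)\qquad\text{for }z\ge\tfrac12 .\label{L3}
\end{align}
Moreover $|G_\pm|\le CMz$, and for $0\le k\le2$,
\begin{equation}\label{L4}
|D^k\varphi|+|D^k\varphi_t|\le CM,\qquad|D^kG_\pm|+\lambda|D^k\p_tG_\pm|\le CM(1-z)^{-4}.
\end{equation}
\end{lem}

\begin{proof}
Let $U_\pm$ solve $H_\pm U_\pm=0$ in $Q_{2R}\times(0,1)\times(-2R,0]$, with data $z\,u_\pm(x',1,t)$ on the parabolic boundary. By \eqref{hyp}, these data differ from $a_\pm z$ by $O(\eps)$, and $H_\pm(a_\pm z)=O(\eps)$. The maximum principle, with a multiple of $2-z^2$ as barrier, shows that
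$$v_\pm:=\eps^{-1}(U_\pm-a_\pm z)$$
is bounded by a universal constant.

Extend $U_\pm$ oddly in $z$. For fixed $t_0$, the function $U_\pm-a_\pm(t_0)z$ solves the homogeneous equation, and it is $O(\eps)$ for $t_0-\lambda\le t\le t_0$. Interior estimates give, for $x'\in Q_{R+1}$, $t\ge-R$ and all $k$,
\begin{equation}\label{vest}
|D^kv_\pm|+\lambda|D^k\p_tv_\pm|\le C(k)(1-z)^{-k-2}.
\end{equation}
For $z>\eps$ we have $H_\pm u_\pm=\pm\lambda\kappa_\pm b'\p_zu_\pm\pm f$. By the interior gradient estimate, this is $O(\eps)$ for $\frac14\le z\le1$, $x'\in Q_{R+1}$, $t\ge-R-1$. The difference $u_\pm-U_\pm$ is $O(\eps)$ and vanishes on $\{z=1\}$. The boundary Lipschitz estimate then gives, for $x'\in\overline Q_R$ and $t\ge-R$,
\begin{equation}\label{top}
|u_\pm-U_\pm|\le C\eps(1-z),\qquad\tfrac12\le z\le1 .
\end{equation}

Let $\chi(x')$ be a cutoff equal to $1$ on $Q_R$ and supported in $Q_{R+1}$, and set
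$$g:=\chi\,(\p_zv_--\p_zv_+)(x',0,t).$$
By \eqref{vest}, $\|g(\cdot,t)\|_{H^k}\le C(k)M$ for all $k$. Using the Fourier transform in $x'$, define
$$\hat\varphi(\xi,t):=\int_{-R}^t\exp\Big(-|\xi|\coth|\xi|\int_\tau^ta\Big)\,\hat g(\xi,\tau)\,d\tau,\qquad\hat\Phi:=\frac{\sinh(|\xi|(1-z))}{\sinh|\xi|}\,\hat\varphi .$$
Then $\Phi$ is harmonic in $(x',z)$, equals $\varphi$ on $\{z=0\}$, and vanishes on $\{z=1\}$. Also $\varphi$ solves \eqref{LP}, that is,
$$\varphi_t=g+a\,\p_z\Phi\qquad\text{on }\{z=0\}.$$
Since $a|\xi|\coth|\xi|\ge K^{-1}$, all Sobolev norms of $\varphi(\cdot,t)$ are bounded by $C(k)M$. By the equation the same is true for $\varphi_t$. Hence $|D^k\Phi|+|D^k\Phi_t|\le C(k)M$.

Finally set
$$G_\pm:=v_\pm\pm a_\pm(\varphi-\Phi).$$
Then \eqref{L1} is the equation for $\varphi$. From $a_\pm z+\eps G_\pm=U_\pm\pm\eps a_\pm(\varphi-\Phi)$ and $\lambda+\lambda|a'_\pm|\le2\eps$ we get \eqref{L2}. Estimate \eqref{L3} follows from \eqref{top} and $|\Phi|\le CM(1-z)$. The remaining bounds follow from $|v_\pm|\le C$, \eqref{vest} and the bounds on $\Phi$.
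\end{proof}

\subsection{Proof of Proposition \ref{IF}}
We turn the functions of Lemma \ref{linear} into barriers by adding a slowly varying correction. Let $\gamma:=(8K)^{-1}$, and fix $\mu>0$ with $\mu\le\gamma$ and $(K+1)\mu^2\le\gamma$. Define
$$\omega(x',t):=\sigma\Big(e^{-\mu t}+\sum_{i<n}\cosh(\mu x_i)\Big),\qquad\sigma:=2C_*Me^{-\mu R},$$
where $C_*$ is a large universal constant chosen in Step 3. In $\overline Q_R\times[-R,0]$,
\begin{equation}\label{om}
\sigma\le\omega\le2nC_*M,\qquad|\omega_t|\le\mu\omega,\qquad0\le\Delta\omega\le\mu^2\omega .
\end{equation}
Moreover $\omega\ge C_*M$ when $x'\in\p Q_R$ or $t=-R$. Set
$$\psi:=\varphi+\omega,\qquad d:=x_n-b(t)-\eps\psi,$$
$$P_\pm(x',z,t):=a_\pm z+\eps G_\pm\pm\eps\omega\big(a_\pm z-\gamma(2z-z^2)\big),\qquad\Psi_\pm:=P_\pm(x',\pm d,t).$$
We apply Lemma \ref{comp} in
$$D:=\{x'\in Q_R,\ |x_n-b(t)|<1-2s,\ -R<t\le0\},$$
where $s=s(R)$ is chosen in Step 3. For $\eta$ small, $|d|\le1-s$ in $D$. Below $z$ stands for $\pm d$.

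\medskip
\textbf{Step 1: the equations.} We have $\p_zP_\pm=a_\pm+O(C(R)\eps)$, and both $D^2P_\pm$ and $\nabla_{x'}d$ are $O(C(R)\eps)$. Also $\Delta d=-\eps\Delta\psi$ and $\lambda d_t=o(\eps)$. By the chain rule,
$$H_\pm\Psi_\pm=H_\pm P_\pm\pm\eps a_\pm\Delta\psi+o(\eps).$$
By \eqref{L2} the terms containing $\Delta\varphi$ cancel. Using \eqref{om} we find
\begin{align*}
\pm H_\pm\Psi_\pm&=\eps\Big[\big(a_\pm(1-z)+\gamma(2z-z^2)\big)\Delta\omega-2\gamma\omega\Big]+o(\eps)\\
&\le-\eps\gamma\sigma+o(\eps)\le-\|f\| .
\end{align*}

\textbf{Step 2: the free boundary condition.} On $\{d=0\}$ we have $\nabla\Psi_\pm=\pm\p_zP_\pm\nabla d$ and $|\nabla d|^2=1+o(\eps)$. By \eqref{L1},
$$\nabla d\cdot(\nabla\Psi_++\nabla\Psi_-)=a_+-a_--\eps\varphi_t+\eps\omega(a-4\gamma)+o(\eps),$$
while
$$d_t=a_+-a_--\eps\varphi_t-\eps\omega_t .$$
Since $a\ge8\gamma$, the first quantity exceeds the second by at least $3\eps\gamma\sigma+o(\eps)>0$.

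\medskip
\textbf{Step 3: the ordering on $\p_pD$.} Consider first the points where $x'\in\p Q_R$ or $t=-R$. There $\omega\ge C_*M$, so $1<\psi\le1/\eps$ if $C_*$ is large and $\eta$ is small. In particular $\{d\ge0\}\subset\Omega^+$. Since $\pm(x_n-b)=z\pm\eps\psi$ and $0\le z\le1$, \eqref{hyp} gives
\begin{align*}
u^+&\ge(a_+-\eps)\,z\,\big(1+\eps(\psi-1)\big)\ge z\big(a_+(1+\eps\omega)-CM\eps\big)&&\text{if }d\ge0,\\
u^-&\le(a_-+\eps)\,z\,\big(1-\eps(\psi-1)\big)\le z\big(a_-(1-\eps\omega)+CM\eps\big)&&\text{if }d\le0 .
\end{align*}
(The first inequality is trivial when $a_+<\eps$.) On the other hand, from $|G_\pm|\le CMz$ and $2z-z^2\ge z$,
\begin{align*}
\Psi_+&\le z\big(a_+(1+\eps\omega)+CM\eps-\gamma\eps\omega\big),\\
\Psi_-&\ge z\big(a_-(1-\eps\omega)-CM\eps+\gamma\eps\omega\big).
\end{align*}
The constant $C$ in these four lines does not depend on $C_*$. So \eqref{order} holds at these points once $\gamma C_*\ge2C$. No lower bound on $a_+$ or $a_-$ separately has been used.

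Consider next the faces $x_n-b=\pm(1-2s)$. They lie in $\Omega^\pm\cap\{\pm d>0\}$, and there $z=1-2s\mp\eps\psi$. By \eqref{L3} and \eqref{L4},
\begin{align*}
\pm(u^\pm-\Psi_\pm)&=\eps\omega\big(a_\pm(1-z)+\gamma(2z-z^2)\big)+O(M\eps s)+o(\eps)\\
&\ge\eps\big(\tfrac12\gamma\sigma-CMs\big)+o(\eps).
\end{align*}
This is positive if $s:=ce^{-\mu R}$ with $c$ small.

By Lemma \ref{comp}, \eqref{order} holds in $\overline D$. Exchanging the phases and reflecting $x_n$ changes $\varphi$ into $-\varphi$ and exchanges $G_+$ with $G_-$. So we also have the opposite bounds, with $\omega$ replaced by $-\omega$ in $d$ and $\Psi_\pm$: namely $\{d\le0\}\subset\Omega^-$, $u^-\ge\Psi_-$ and $u^+\le\Psi_+$.

\medskip
\textbf{Step 4: the new planes.} Let $\rho:=e^{-\mu R/2}$, and take $\eta$ so small that $\eps M\le\rho$. In $\cC_\rho$ we have $|x_n-b|\le C\rho$ and $\omega\le CM\rho^2$. Set
$$\hat a_\pm:=a_\pm+\eps\,\p_zG_\pm(0,0,t),\qquad\hat b:=b+\eps\varphi(0,t),$$
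$$\hat\ell:=x_n-\eps\nabla\varphi(0,0)\cdot x'-\hat b(t).$$
By \eqref{L1} and \eqref{L4},
$$\hat b'=\hat a_--\hat a_+,\qquad\lambda|\hat a_\pm'|\le CM\eps .$$
For both barriers, Taylor's formula gives
$$|d-\hat\ell|\le CM\eps\rho^2\quad\text{in }\cC_\rho,\qquad|P_\pm-\hat a_\pm z|\le CM\eps\rho\,z\quad\text{for }|x'|,\,z,\,|t|\le C\rho .$$
The upper barriers for $u^\pm$ are nonnegative, so $\hat a_\pm\ge-CM\eps\rho$. Thus, with $\hat\eps:=CM\eps\rho$, we have $\hat a_\pm\ge-\hat\eps$ and, in $\cC_\rho$,
$$\{\pm\hat\ell>\hat\eps\rho\}\subset\Omega^\pm,\qquad(\hat a_\pm-\hat\eps)(\pm\hat\ell-\hat\eps\rho)^+\le u^\pm\le(\hat a_\pm+\hat\eps)(\pm\hat\ell+\hat\eps\rho)^+ .$$
Let $J:=|\nabla\hat\ell|$, so that $1\le J\le1+C\hat\eps$, and define
$$\tilde\nu:=\nabla\hat\ell/J,\qquad\tilde b:=\hat b/J,\qquad\tilde a_\pm:=\hat a_\pm/J+\hat\eps\ge0 .$$
Then $\tilde b'=\tilde a_--\tilde a_+$, and $u$ is $C\hat\eps$-flat in $\cC_\rho$.

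We return to the original variables and the original $\eps$, and set $\theta:=\rho/L$. We have shown that $u$ is $CML^2\theta\eps$-flat in $\cC_\theta$, and that $|\tilde\nu-e_n|+|\tilde a_\pm-a_\pm|\le CML\eps$. As $R\to\infty$, $ML^2$ grows polynomially and $\theta$ decays exponentially. We fix $R$ so that $CML^2\theta\le\theta^\alpha$, and then $\eta$ as required above. \qed

\section{Estimates of higher order}\label{S5}

Here we prove part b) of Theorem \ref{Main2}, by difference quotients. We flatten $\Gamma$ with a vertical shift, which does not require $\nabla u^\pm\ne0$. Let
$$U_\pm(x',z,t):=u^\pm(x',h(x',t)\pm z,t),\qquad Z_r:=B_r'\times(0,\tfrac r4)\times(-\tfrac r{4K},0].$$
In $Z_{2/3}$ we have, in the weak sense,
\begin{equation}\label{sys}
\begin{cases}
H_\pm U_\pm=\dv\mathcal F_\pm(\nabla h,\nabla U_\pm)\pm\lambda\kappa_\pm h_t\,\p_zU_\pm\pm f_\pm(x',h\pm z,t),\\
U_\pm=0,\quad h_t=(1+|\nabla h|^2)(\p_zU_--\p_zU_+)\qquad\text{on }\{z=0\},
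\end{cases}
\end{equation}
where $\mathcal F_\pm(p,\xi):=(\mp\xi_np,\ \mp p\cdot\xi'+|p|^2\xi_n)$.

We write $|\cdot|_r$ for the sup norm on $Z_r$, and $[\,\cdot\,]_r$ for the H\"older seminorm of exponent $\frac12$ with respect to \eqref{dist}. Norms of pairs indexed by $\pm$ are summed. By Section \ref{S3}, $\nabla U_\pm$, $\nabla h$ and $h_t$ have universally bounded norms of both kinds on $Z_{2/3}$. So do the slopes $a_\pm$ of Theorem \ref{Main2}. Since $|h-b|+|U_\pm-a_\pm z|\le C\eps_1$, interpolation gives
\begin{equation}\label{small}
|\nabla h|+|\nabla U_\pm-a_\pm(t)e_n|\le\delta:=C\eps_1^{1/3}\qquad\text{in }Z_{2/3}.
\end{equation}

We use the following form of the Schauder estimate \cite[Chapter IV]{L}. Let $\frac12\le r<s\le\frac23$. If $H_\pm w=\dv F+E$ in $Z_s$ and $w=0$ on $\{z=0\}$, then
\begin{equation}\label{sch}
(s-r)^{-1/2}|\nabla w|_r+[\nabla w]_r\le C\big([F]_s+|E|_s+(s-r)^{-3/2}|w|_s\big).
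\end{equation}
It follows from the interior and boundary estimates in cylinders of radius $\varrho=c(s-r)$ and duration $\lambda\varrho^2$, so $C$ is universal.

\begin{lem}\label{schauder}
Let $\frac12\le r<s\le\frac23$. Assume that $W_\pm$ and $g(x',t)$ satisfy, in $Z_s$,
\begin{equation}\label{linsys}
\begin{cases}
H_\pm W_\pm=\mp a_\pm\Delta g+\dv F_\pm+E_\pm,\\
W_\pm=0,\quad g_t=\p_zW_--\p_zW_++G\qquad\text{on }\{z=0\},
\end{cases}
\end{equation}
and that $[\nabla W]_s+[\nabla g]_s<\infty$. Then, with $C$ and $m$ universal,
$$[\nabla W]_r+[\nabla g]_r\le C\big([F]_s+[G]_s\big)+C(s-r)^{-m}S,$$
where $S$ is the sum of the sup norms of $W,\nabla W,g,\nabla g,E,G$ on $Z_s$.
\end{lem}

\begin{proof}
Let $r<r_1<r_2<r_3<s$ be equally spaced. We write $X$ for any quantity of the form of the desired right hand side. Note that $|g_t|\le CS$.

Let $\tilde g:=\chi g$, where $\chi(x')$ is a cutoff equal to $1$ on $B'_{r_3}$ and supported in $B'_s$. Let $\Phi(\cdot,t)$ be the Poisson extension of $\tilde g(\cdot,t)$ to $\{z>0\}$, so that $|\Phi|+|\Phi_t|\le CS$. The functions
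$$Y_\pm:=W_\pm\mp a_\pm(\tilde g-\Phi)$$
vanish on $\{z=0\}$. Since $\lambda|a_\pm'|\le1$, they solve $H_\pm Y_\pm=\dv F_\pm+O(S)$ in $Z_{r_3}$. By \eqref{sch},
$$(s-r)^{-1/2}|\nabla Y|_{r_2}+[\nabla Y]_{r_2}\le X .$$
As $\p_z\Phi=-|D|\tilde g$ on $\{z=0\}$, the boundary condition in $Z_{r_2}$ becomes
$$\tilde g_t+a|D|\tilde g=k,\qquad k:=\p_zY_--\p_zY_++G,\qquad a:=a_++a_- .$$

Let $\zeta(x',t)$ be a cutoff equal to $1$ on $Z_{r_1}$ and vanishing outside $Z_{r_2}$. Then $w:=\zeta\tilde g$ has zero initial data and solves, on all of $\R^{n-1}$,
$$w_t+a|D|w=\tilde k:=\zeta k+\zeta_t\tilde g+a\big(|D|(\zeta\tilde g)-\zeta|D|\tilde g\big).$$
The commutator equals
$$\tilde g\,|D|\zeta-c_n\int_{\R^{n-1}}\frac{(\zeta(x'+\xi)-\zeta(x'))(\tilde g(x'+\xi)-\tilde g(x'))}{|\xi|^n}\,d\xi .$$
When $x'$ moves by $\varrho\le1$, the numerator changes by at most
$$C\|\zeta\|_{C^2}\|\tilde g\|_{C^1}\min\{|\xi|,1\}\min\{|\xi|,\varrho\}.$$
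Hence the commutator is bounded in $C^{1/2}_{x'}$ by $C(s-r)^{-m}S$, and $[\tilde k(\cdot,t)]_{C^{1/2}}\le X$ for every $t$.

After the bi-Lipschitz change of time $t\mapsto\int^ta$ we may assume $a=1$. Then $w(t)=\int^t\mathcal P_{t-\tau}*\tilde k(\tau)\,d\tau$, with $\mathcal P$ the Poisson kernel. The derivatives of $\mathcal P_\tau$ have zero mean, so for $k_0\in C^{1/2}(\R^{n-1})$,
$$|\nabla\mathcal P_\tau*k_0|\le C\tau^{-1/2}[k_0]_{C^{1/2}},\qquad|\nabla_{x',\tau}\nabla\mathcal P_\tau*k_0|\le C\tau^{-3/2}[k_0]_{C^{1/2}} .$$
Therefore the increment of $\nabla w$ over a distance $\varrho$ in $(x',t)$ is at most
$$X\int_0^\infty\min\{\tau^{-1/2},\varrho\tau^{-3/2}\}\,d\tau\le4X\varrho^{1/2}.$$
Since $\lambda\le1$, this gives $[\nabla g]_{r_1}\le X$. We conclude by applying \eqref{sch} to $W_\pm$ in $Z_{r_1}$, with the vector fields $F_\pm\mp a_\pm(\nabla g,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}, part b)]
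Let $\p^\beta$ denote a derivative in the variables $(x',t)$. We say that $P(\beta)$ holds if $\nabla\p^\beta U_\pm$, $\nabla\p^\beta h$ and $\p^\beta h_t$ exist and have finite norms $|\cdot|_r+[\,\cdot\,]_r$ for every $r<\frac23$. We know $P(0)$. Assume that $P$ holds for all multi-indices of order at most $j$, and let $|\beta|=j$.

\textbf{Step 1: difference quotients.} Let $e$ be one of the directions $x_1,\dots,x_{n-1},t$. We claim that $P(\beta+e)$ holds if $\p_e\p^\beta U_\pm$ is bounded on each $Z_r$, $r<\frac23$.

Fix $s_0<\frac23$. Let $W_\pm$ and $g$ be backward difference quotients of $\p^\beta U_\pm$ and $\p^\beta h$ in the direction $e$. They are bounded on $Z_{s_0}$ independently of the step. We apply $\p^\beta$ and the difference quotient to \eqref{sys}. Apart from $f_\pm$, the nonlinearities are polynomials, and the differential of $\mathcal F_\pm$ at $(0,a_\pm e_n)$ maps $(\nabla g,\nabla W_\pm)$ to $(\mp a_\pm\nabla g,0)$. By the Leibniz rule and \eqref{small}, for small steps we obtain \eqref{linsys} with
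$$(F,G)=A\,(\nabla W,\nabla g)+A_0,\qquad E=B\,(\nabla W,g_t)+B_0 .$$
Here $|A|\le C\delta$ and $[A]_{s_0}+|B|\le C$, with $C$ independent of $\beta$. The term $A_0$ is a sum of products of translates and averages of derivatives of $\nabla h,\nabla U_\pm$ of order at most $j$, so its H\"older norm is bounded independently of the step. In the same way $B_0$ is bounded.

Let $N(r):=[\nabla W]_r+[\nabla g]_r$, which is finite for each step. For $\frac12\le r<s\le s_0$, Lemma \ref{schauder} gives
$$N(r)\le C\delta N(s)+C'(s-r)^{-m}\big(1+|\nabla W|_s+|\nabla g|_s\big),$$
where $C$ is universal and $C'$ is independent of the step. We fix $\eps_1$ once and for all so that $C\delta\le\frac14$. By interpolation, $|\nabla W|_s+|\nabla g|_s\le\varsigma N(s)+C'\varsigma^{-2}$ for small $\varsigma>0$. Hence
$$N(r)\le\tfrac12N(s)+C''(s-r)^{-3m}.$$
Iterating along radii that increase geometrically to $s_0$ (see \cite[Lemma 6.1]{G}) yields $N(r)\le CC''(s_0-r)^{-3m}$. The boundary equation then bounds the H\"older norm of $g_t$. Letting the step tend to zero proves the claim.

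\textbf{Step 2: space directions.} For $e=x_i$ the boundedness required in Step 1 is part of $P(\beta)$. So $P(\beta+e_i)$ holds for all $i<n$. If $\beta$ is purely spatial, only purely spatial multi-indices enter the argument, and all constants are independent of $\lambda$. This gives the bounds in b).

\textbf{Step 3: the time direction.} By Step 2, all derivatives of order at most $j$ of $\nabla h$, $D^2h$ and $h_t$ are H\"older continuous. In nondivergence form, \eqref{sys} reads
\begin{equation}\label{nondiv}
\lambda\kappa_\pm\p_tU_\pm=A_\pm^{il}(\nabla h)\,\p_{il}U_\pm\pm(\lambda\kappa_\pm h_t-\Delta h)\,\p_zU_\pm\pm f_\pm,
\end{equation}
with $A_\pm$ uniformly elliptic. We may differentiate it $j$ times in $(x',t)$ for $z>0$, since $u$ is smooth inside each phase. By induction on $|\beta'|\le j$, the function $\p^{\beta'}U_\pm$ solves an equation with H\"older coefficients and H\"older right hand side, and vanishes on $\{z=0\}$. By the boundary Schauder estimates it belongs to the parabolic class $C^{2,1/2}$ up to $\{z=0\}$. In particular $\p_t\p^\beta U_\pm$ is bounded on each $Z_r$, and Step 1 applies with $e=t$.

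This completes the induction, so $P(\beta)$ holds for all $\beta$ and $h\in C^\infty$. Solving \eqref{nondiv} for $\p_{zz}U_\pm$ and differentiating, we bound all remaining derivatives of $U_\pm$.
\end{proof}

\section{Viscosity solutions and comparison}\label{S6}

\begin{proof}[Proof of Lemma \ref{comp}]
By the maximum principle, $\Psi_-\ge0$. Suppose that $\overline D\cap\{d\ge0\}\subset\Omega^+$ for all times $t<t_0$. For those times, $\Psi_+-u^+$ is a subsolution of $H_+$ wherever it is positive. Likewise $u^--\Psi_-$ is a subsolution of $H_-$ wherever it is positive, because such points lie in $\Omega^-$. Both differences are nonpositive on $\{d=0\}$ and on $\p_pD$. So the two inequalities in \eqref{order} hold for $t\le t_0$.

It remains to show that the compact set $(\overline D\cap\{d\ge0\})\setminus\Omega^+$ is empty. Otherwise, let $(x_0,t_0)$ be a point of it with least time. It is not on $\p_pD$, and it is a limit of points of $\{d>0,\ t<t_0\}\subset\Omega^+$. Therefore it is not in $\Omega^-$, and it belongs to $\Gamma$.

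If $d(x_0,t_0)>0$, then Definition \ref{visc}, with $p=q=0$ and the test function $(x-x_0)_n-(t-t_0)$, gives $-1\ge0$. So $d(x_0,t_0)=0$, and we may normalize $|\nabla d(x_0,t_0)|=1$. At this point let
$$p_0:=\nabla d\cdot\nabla\Psi_+,\qquad q_0:=-\nabla d\cdot\nabla\Psi_-\ge0 .$$
For each $\varsigma>0$ we have $u\ge(p_0-\varsigma)^+d^+-(q_0+\varsigma)d^-$ near $(x_0,t_0)$, for $t<t_0$. Hence $d_t\ge p_0-q_0$ at $(x_0,t_0)$, which contradicts (ii).
\end{proof}

We close by comparing Definition \ref{visc} with the usual one, which forbids contact with strict classical subsolutions and supersolutions having nonzero gradient.

\begin{rem}
Let $d,p,q$ be as in Definition \ref{visc}, and suppose that $d_t<p-q$ at $(x_0,t_0)$. After lowering $d$ slightly for $t\le t_0$, we may assume that it is a polynomial. Let $\phi:=d+Nd^2$ with $N$ large.

If $p>0$, take $p'<p$ and $q'>q$ close to $p$ and $q$. Then $p'\phi^+-q'\phi^-$ is a strict classical subsolution that touches $u$ from below, which the usual definition forbids. If $p=0$, and $u>0$, $f\ge0$ in $\Omega^+$, then the Hopf lemma allows us to increase $p$, and we are back in the first case. So for $f=0$ the usual two-phase viscosity solutions with $\{u=0\}=\p\{u>0\}=\p\{u<0\}$ satisfy Definition \ref{visc}.

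For a one-phase solution in the sense of \cite{DFS}, take $\Omega^+=\{u>0\}$ and let $\Omega^-$ be the interior of $\{u=0\}$. The condition for $(u,\Omega^+)$ follows as above, using $p'\phi^+$. In the condition for $(-u,\Omega^-)$ necessarily $p=0$. If it failed, the strict supersolution $(-q'\phi)^+$ would touch $u$ from above at a free boundary point. Thus Theorem \ref{Main} contains \cite[Theorem 1.1]{DFS}.
\end{rem}

\begin{rem}
For sources of arbitrary sign, the tests with $p=0$ are needed to impose the Stefan condition on a degenerate phase. For example, $u=((x_n-t)^+)^2$ solves the interior equations with a locally bounded $f$ and passes every test with $p>0$, although its front moves while both fluxes vanish.

If in Theorem \ref{Main2} we have $a_+\ge K^{-1}$, the tests with $p=0$ for $(u,\Omega^+)$ are not used. Indeed, the barriers of Section \ref{S4} then satisfy $\Psi_+\ge cd$. In the proof of Lemma \ref{comp}, a first contact must therefore occur on $\{d=0\}$, and with $p_0>0$. The same applies to the other phase.
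\end{rem}

\end{document}
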